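\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Ramanujan Conjecture for Higher Covers]{On Kubota's Theta Functions and the Metaplectic Ramanujan Conjecture for Covers of Higher Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the square-free Fourier coefficients of automorphic forms on the $n$-fold cover of $\SL_2$ over any number field containing the $n$-th roots of unity. For Kubota's quartic and quintic theta functions, the convexity exponent $1/4$ is lowered to $1/6$ and $3/14$, respectively, at every square-free index. For cusp forms and theta functions of any degree, we obtain a power saving unless the index is essentially prime, and the Weyl exponent $1/6$ when the index is smooth.
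\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Let $\varphi$ be a cusp form on a metaplectic cover of $\SL_2$, and let $d_\varphi(D)$ be the size of its $D$-th Fourier coefficient in the unitary normalization (see \S\ref{sec: definitions}). The metaplectic Ramanujan conjecture predicts that
\begin{equation}\label{eq: exponent}
d_\varphi(D)\ll |D|^{\alpha+\ve},\qquad D\text{ square-free},
\end{equation}
holds with $\alpha=0$. Weil's estimate for Kloosterman sums gives $\alpha=1/4$.

On the double cover this barrier was passed by Iwaniec \cite{Iw} and Duke \cite{Du}, who reached $\alpha=3/14$ by means of the explicit evaluation of Sali\'e sums. Later progress came from Waldspurger's formula, which expresses $d_\varphi(D)^2$ as a central $L$-value. Baruch and Mao \cite{BM} proved this formula over totally real fields. Chai and Qi \cite{CQ} extended it to all number fields and deduced \eqref{eq: exponent} with $\alpha=3/16+\theta/8$, where $\theta\leqslant 7/64$. The cubic moment of Conrey and Iwaniec \cite{CI} leads to the Weyl exponent $\alpha=1/6$; see also \cite{PY,Nel}.

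\subsection{Motivation}

On a cover of general degree $n$, the Kloosterman sums have no elementary evaluation, Whittaker models are not unique, and no Waldspurger formula is available.

The problem is already present for Kubota's theta functions \cite{Kub}, whose coefficients $\tau_n(m)$ govern the asymptotics of sums of Gauss sums of order $n$. Patterson \cite{Pat1} computed $\tau_3(m)$. For $n\geqslant 4$, the relations of Suzuki \cite{Suz} and of Kazhdan and Patterson \cite{KP} leave the values at primes undetermined. Conjectures and computations may be found in \cite{EP,BH}. The general estimate used in the literature \cite{Pat2,DDHL} is the convexity bound $\tau_n(m)\ll|m|^{1/4+\ve}$.

Here we go below $1/4$ by an argument which uses neither Sali\'e's evaluation nor $L$-functions. Throughout, $F$ is a number field containing the $n$-th roots of unity, $O$ is a suitable ring of $S$-integers of $F$, and $|D|$ is the order of $O/D$.

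\subsection{The coefficients of Kubota's theta functions}

The coefficient $\tau_n(m)=\tau_n(m,\eta)$ depends on a class $\eta$ in a finite set, and it is defined in \eqref{eq: tau}.

\begin{thm}[Special case of Theorem \ref{thm: theta}]\label{thm: main1}
Let $n\geqslant 3$. For every square-free $D\in O$ we have
\[
\tau_n(D,\eta)\ll |D|^{\frac12-\frac{2}{n+2}+\ve}.
\]
In particular,
\[
\tau_4(D,\eta)\ll|D|^{\frac16+\ve},\qquad \tau_5(D,\eta)\ll|D|^{\frac3{14}+\ve}.
\]
\end{thm}

For the residue of the quartic Gauss sum series at a square-free index, this replaces the convexity exponent $1/8$ in \cite{DDHL} by $1/24$. In the quintic case $3/20$ is replaced by $4/35$. We know of no earlier power saving for $\tau_5$ at prime indices.

\subsection{The metaplectic Ramanujan conjecture}

Our second theorem holds in every degree.

\begin{thm}\label{thm: main2}
Let $n\geqslant2$, and let $\varphi$ be a form in an irreducible genuine cuspidal representation of the $n$-fold cover of $\SL_2(\BA)$. Let $D\in O$ be square-free, and let $0<\sigma<1$.

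{\rm(1).} For every factorization $D=D_1D_2$ we have
\[
d_\varphi(D)\ll|D|^\ve\big(|D_1|^{\frac12}+|D_2|^{\frac14}\big).
\]

{\rm(2).} If all prime factors of $D$ have norm at most $|D|^\sigma$, then
\[
d_\varphi(D)\ll|D|^{\frac16+\frac\sigma6+\ve}.
\]

{\rm(3).} If all prime factors of $D$ have norm at most $|D|^{1-\sigma}$, then
\[
d_\varphi(D)\ll|D|^{\frac14-\delta+\ve},\qquad \delta=\min\Big\{\frac\sigma4,\frac1{16n+8}\Big\}.
\]

For $n\geqslant 3$ the same three bounds hold for $\tau_n(D,\eta)$.
\end{thm}

Corollary \ref{cor: Gauss} is the corresponding statement for Eisenstein series. For smooth $D$, it gives cancellation in sums of the Gauss sums $g(D,c)$ of any order over ranges as short as $|c|\asymp|D|^{1/3+\ve}$.

These results fall short of a full analogue of Iwaniec's theorem in every degree. For cusp forms, and for theta functions with $n\geqslant6$, we obtain no power saving when $D$ has a prime factor of norm $|D|^{1-o(1)}$. For $n=2$ we do not improve on the cubic moment.

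The proofs combine two observations. The first is that one should regard $\varphi$ as a form whose level $e$ divides the index. The Kloosterman sums in the Kuznetsov formula then vanish unless their modulus is divisible by $e^2$. Thus the diagonal term grows by a factor $|e|$, while the bound for the other terms shrinks by $|e|^{1/2}$. The second is that the periodicity theorem provides a non-tempered amplifier for the theta function. When $n\leqslant5$, this amplifier compensates for the diagonal term even if $e=D$.

Raising the level by positivity is an idea of Iwaniec \cite{Iw}, who averaged over auxiliary prime levels. A family whose level is the discriminant appears in \cite{CI}, on the other side of the Shimura correspondence. The shape of Theorem \ref{thm: main2} (1) is that of Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}. Amplification is used as in \cite{DFI}. For the spectral theory of Kloosterman sums with higher residue symbols, see \cite{LP}.

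\subsection{Structure of the paper}

The coefficients are defined in \S\ref{sec: definitions}, and the two amplifiers are prepared in \S\ref{sec: Hecke}. In \S\ref{sec: basic} we state the inequality on which everything rests. Its proof in \S\ref{sec: proof} uses the trace formula of \S\ref{sec: Kuznetsov} and the local estimates of \S\ref{sec: local}. The bounds announced above are deduced in \S\ref{sec: Ramanujan}.

\subsection*{Notation}

Let $n\geqslant2$. Fix an embedding of $\mu_n\subset F^\times$ into $\BC^\times$ and a nontrivial character $\psi$ of $\BA/F$. Let $S$ be a finite set of places containing the Archimedean places, those above $2n$, and those where $\psi$ is ramified. We take $S$ so large that the ring $O$ of $S$-integers is principal. Put $F_S=\prod_{v\in S}F_v$ and $|x|=\prod_{v\in S}|x|_v$. Then $O$ is a lattice in $F_S$, self-dual with respect to $\psi$. Implied constants may depend on these data, on $\ve$, on the set $\Omega$ fixed in \S\ref{sec: definitions}, and on any fixed form or test function.

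\subsubsection*{Groups}

Let $G=\SL_2$. The $n$-fold cover $\tG_S$ of $G(F_S)$ is the set of pairs $(g,\zeta)$, $\zeta\in\mu_n$, multiplied by means of Kubota's cocycle
\[
\left(\frac{x(g_1g_2)}{x(g_1)},\frac{x(g_1g_2)}{x(g_2)}\right)_S .
\]
Here $(\ ,\ )_S$ is the product of the $n$-th order Hilbert symbols over $S$. At each place, $x(g)$ is the lower left entry of $g$ if this is nonzero, and the lower right entry otherwise. We identify
\[
u(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad h(a)=\begin{pmatrix}a&\\&a^{-1}\end{pmatrix},\qquad w(c)=\begin{pmatrix}&-c^{-1}\\c&\end{pmatrix}
\]
with their lifts having $\zeta=1$. Let $U$ be the group of the $u(x)$. The cocycle is trivial if either argument is in $U$.

The group $\Gamma=G(O)$ embeds in $\tG_S$ through Kubota's symbol \cite{Kub,KP}. The upper triangular elements lift with $\zeta=1$. If $\gamma$ has bottom row $(c,d)$ with $c\neq0$ and upper left entry $\bar d$, then its lift is
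\begin{equation}\label{eq: Bruhat}
\Big(\frac dc\Big)\,u(\bar d/c)\,w(c)\,u(d/c),
\end{equation}
where $(\frac dc)$ is the $n$-th power residue symbol of $O$. Other conventions invert this symbol, which does not affect any statement below. Let $\Gamma_0(e)$ be the subgroup defined by $e\mid c$.

\subsubsection*{Measures}

We give $F_S/O$ and $\BA/F$ volume one, and we fix a Haar measure on $\tG_S$.

\subsubsection*{Exponential sums}

For $\mu,\nu,c\in O$ with $c\neq0$, put
\[
g(\mu,c)=\sum_{d\in(O/c)^\times}\Big(\frac dc\Big)\psi\Big(\frac{\mu d}c\Big),\qquad
K(\mu,\nu;c)=\sum_{d\in(O/c)^\times}\Big(\frac dc\Big)\psi\Big(\frac{\mu\bar d+\nu d}c\Big),
\]
where $d\bar d\equiv1\pmod c$ and $\psi$ is evaluated on $F_S$.

\subsubsection*{Automorphic forms}

A function is genuine if $\varphi(\zeta g)=\zeta\varphi(g)$, and anti-genuine if its complex conjugate is genuine. Let $\CA$ be the space of smooth genuine vectors in $L^2(\Gamma\backslash\tG_S)$. By strong approximation, these are also functions on $G(F)\backslash\tG(\BA)$, invariant under $K_v=G(O_v)$ for all $v\notin S$. Every genuine square-integrable automorphic form lies in $\CA$ once $S$ is large enough. We write
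\[
R(f)\varphi(g)=\int_{\tG_S}f(g')\varphi(gg')\,dg'.
\]

\section{Definition of Two Fourier Coefficients}\label{sec: definitions}

\subsection{Definition of $d_\varphi(m)$}

For nonzero $m\in O$, let
\[
W_\varphi^m(g)=\int_{\BA/F}\varphi(u(x)g)\psi(-mx)\,dx .
\]
When $g\in\tG_S$, the integral may be taken over $F_S/O$. Fix a compact set $\Omega\subset F_S^\times$ which meets every square class, and define
\begin{equation}\label{eq: d}
d_\varphi(m)=|m|^{\frac12}\max\big\{|W^m_\varphi(h(a))| : a\in F_S^\times,\ ma^2\in\Omega\big\}.
\end{equation}
In classical terms, we evaluate the $m$-th term of the Fourier expansion at height about $1/m$. The exponent $\alpha$ in \eqref{eq: exponent} is then normalized as in \cite[\S8]{CQ}.

\subsection{Definition of $\tau_n(m,\eta)$}

Let $n\geqslant3$. For a class $\eta$ in the finite group $F_S^\times/F_S^{\times n}$, Kubota's Dirichlet series is
\[
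Z(s,m,\eta)=\sum_{c\in(O\cap\eta)/O^{\times n}}\frac{g(m,c)}{|c|^{1+s}}.
\]
It continues meromorphically, with at most a simple pole at $s=1/n$; see \cite{KP} or \cite[\S2]{BH}. Define
\begin{equation}\label{eq: tau}
\tau_n(m,\eta)=|m|^{\frac1{2n}}\Res_{s=1/n}Z(s,m,\eta).
\end{equation}

\begin{lem}\label{lem: tau and d}
There are forms $\vartheta_\xi\in\CA$, indexed by $\xi\in F_S^\times/F_S^{\times n}$, such that
\[
|\tau_n(m,\eta)|\ll\max_\xi d_{\vartheta_\xi}(m)
\]
for all $m$ and $\eta$.
\end{lem}

\begin{proof}
Since $n\geqslant3$, all Archimedean places are complex. Let $\beta_s=\prod_{v\in S}\beta_v$, where $\beta_v(x)=(1+|x|_v)^{-1-s}$ for complex $v$. For finite $v$, let $\beta_v$ be the characteristic function of a ball about $0$, so small that $\psi_v(\omega_vx)=1$ on it for all $\omega\in\Omega$. For $s>0$ the complex factors are superpositions of Gaussians. Hence
\[
\widehat\beta_s(\omega)=\int_{F_S}\beta_s(x)\psi(-\omega x)\,dx
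\]
is positive on $\Omega$. Set
\[
\phi_s\big(\zeta u(y)w(t)u(x)\big)=\zeta\,\mathbf 1_\xi(t)\,|t|^{-1-s}\beta_s(x).
\]
This extends continuously to $\tG_S$. It is spherical at the complex places and supported in the big cell at the finite places of $S$. Moreover, $\phi_s(h(b)g)=|b|^{1+s}\phi_s(g)$ for $b\in F_S^{\times n}$. Thus
\[
E(g,s)=\sum_{\gamma\in U(O)h(O^{\times n})\backslash\Gamma}\phi_s(\gamma g)
\]
is a Kubota Eisenstein series. Its residue $\vartheta_\xi$ at $s=1/n$ is a square-integrable automorphic form \cite{Kub,KP}.

We have
\begin{equation}\label{eq: move h}
w(c)u(x)h(a)=(a,ca^2)_S\,w(ca)\,u(x/a^2),
\end{equation}
and the Hilbert symbol is constant as $c$ runs over a class modulo $n$-th powers. Unfolding with \eqref{eq: Bruhat} therefore gives
\[
W^m_{E(\cdot,s)}(h(a))=\zeta\,|a|^{1-s}\,\widehat\beta_s(ma^2)\,Z(s,m,a^{-1}\xi)
\]
for some $\zeta\in\mu_n$. Choose $a$ with $ma^2\in\Omega$, put $\xi=a\eta$, and take residues. Since $|a|\asymp|m|^{-1/2}$, the lemma follows.
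\end{proof}

\section{Results on Periodicity and Hecke Operators}\label{sec: Hecke}

\subsection{The periodicity theorem}

The following theorem is proved in \cite{KP}; see also \cite{Hof,EP} and \cite[\S1]{BH}.

\begin{thm}[Kazhdan--Patterson]\label{thm: periodicity}
For nonzero $m,\ell\in O$, the residues of $Z(s,m\ell^n,\eta)$ and $Z(s,m,\eta)$ at $s=1/n$ are equal. Equivalently,
\[
\tau_n(m\ell^n,\eta)=|\ell|^{\frac12}\tau_n(m,\eta).
\]
\end{thm}

\subsection{A substitute for cusp forms}

\begin{lem}\label{lem: Hecke}
Suppose that $\varphi\in\CA$ lies in an irreducible automorphic representation. If $\ell$ is a prime of $O$ not dividing $m$, then
\[
d_\varphi(m)\leqslant2\sum_{i=1}^{2n}d_\varphi(m\ell^{2i}).
\]
\end{lem}

\begin{proof}
Let $v$ be the place of $\ell$. The anti-genuine spherical Hecke algebra at $v$ contains a function $T$ which is supported on $\mu_nK_vh(\ell^n)K_v$ and has absolute value $|\ell|^{-n}$ there. This algebra is commutative, so $T$ acts on $\varphi$ by a scalar $\lambda$; see \cite{McN}. The double coset $K_vh(\ell^n)K_v$ is the disjoint union of the cosets
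\[
u(b\ell^{i-n})h(\ell^i)K_v,\qquad -n\leqslant i\leqslant n,\quad b\bmod\ell^{n+i},
\]
where $b$ is a unit if $|i|<n$.

Choose $a$ attaining the maximum in \eqref{eq: d}, and put
\[
z_j=|m|^{\frac12}|\ell|^j\,W^m_\varphi\big(h(a)h(\ell^j)_v\big).
\]
Then $z_j=0$ for $j<0$, and $|z_0|=d_\varphi(m)$. Left invariance under $h(\ell^j)\in G(F)$ shows that $|z_j|\leqslant d_\varphi(m\ell^{2j})$ for $j>0$. The coset decomposition gives
\begin{equation}\label{eq: recursion}
\lambda z_j=\sum_{i=-n}^n c_{i,j}z_{j+i},\qquad |c_{i,j}|\leqslant1,\quad |c_{-n,j}|=1.
\end{equation}
Conjugation by $h(O_v^\times)$ shows that $T(u(b\ell^{-n}))$ depends only on the class of the unit $b$ modulo squares, hence only on $b$ modulo $\ell$. Since $n\geqslant 2$ and $\ell\nmid m$, it follows that
\[
c_{0,0}=\sum_{b\in(O/\ell^n)^\times}T(u(b\ell^{-n}))\,\psi_v(mb\ell^{-n})=0.
\]
If $|\lambda|\geqslant1$, then \eqref{eq: recursion} with $j=0$ gives $|z_0|\leqslant\sum_{i=1}^n|z_i|$. If $|\lambda|<1$, then \eqref{eq: recursion} with $j=n$ gives $|z_0|\leqslant|z_n|+\sum_{i=1}^{2n}|z_i|$.
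\end{proof}

\section{The Basic Inequality}\label{sec: basic}

The next theorem does not require an eigenform, nor cuspidality.

\begin{thm}\label{thm: basic}
Fix $f\in C_c^\infty(\tG_S)$. Let $\varphi=R(f)\varphi_0$, where $\varphi_0\in L^2(\Gamma\backslash\tG_S)$ is genuine. Let $e\in O$ be square-free. Let $\CM\subset O$ be a set of nonzero, pairwise non-associate elements, all prime to $e$ and of norm at most $M$. Then
\begin{equation}\label{eq: basic}
\sum_{m\in\CM}d_\varphi(em)^2\ll(|e|M)^\ve\big(|e|+\#\CM\cdot M^{\frac12}\big)\|\varphi_0\|^2 .
\end{equation}
The implied constant is independent of $\varphi_0$, $e$, $M$ and $\CM$.
\end{thm}

By the theorem of Dixmier and Malliavin \cite{DM}, every element of $\CA$ is a finite sum of functions $R(f)\varphi_0$. So \eqref{eq: basic} holds for each fixed $\varphi\in\CA$, with $\|\varphi_0\|^2$ absorbed into the implied constant.

\section{Review of the Kuznetsov Trace Formula}\label{sec: Kuznetsov}

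We need only the geometric side. Since $\varphi_0$ is genuine, we may assume that $f$ is anti-genuine. Put
\[
k(g)=\int_{\tG_S}f(gg')\overline{f(g')}\,dg'.
\]
This function is also anti-genuine and compactly supported.

\subsection{Poincar\'e series of level $e$}

For each nonzero $\mu\in O$, fix $a_\mu$ attaining the maximum in the definition of $d_\varphi(\mu)$. Define a compactly supported function on $\Gamma_0(e)\backslash\tG_S$ by
\[
P_\mu(g)=|\mu|^{\frac12}\int_{F_S/O}\sum_{\gamma\in\Gamma_0(e)}f\big(h(a_\mu)^{-1}u(-x)\gamma g\big)\psi(-\mu x)\,dx.
\]
Unfolding gives
\begin{equation}\label{eq: pairing}
d_\varphi(\mu)=\Big|\int_{\Gamma_0(e)\backslash\tG_S}P_\mu(g)\varphi_0(g)\,dg\Big|.
\end{equation}
Write $a=a_\mu$ and $a'=a_\nu$. Unfolding once more, the inner product $J(\mu,\nu)$ of $P_\mu$ and $P_\nu$ on $\Gamma_0(e)\backslash\tG_S$ equals
\[
|\mu\nu|^{\frac12}\iint_{(F_S/O)^2}\sum_{\gamma\in\Gamma_0(e)}k\big(h(a)^{-1}u(-x)\gamma u(y)h(a')\big)\psi(\nu y-\mu x)\,dx\,dy.
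\]

\subsection{The geometric expansion}

For $t\in F_S^\times$, let
\[
I(t)=\iint_{F_S^2}\big|k(u(x)w(t)u(y))\big|\,dx\,dy.
\]

\begin{prop}\label{prop: geometric}
Suppose that $\mu$ and $\nu$ are either equal or non-associate. Then
\[
J(\mu,\nu)\ll\mathbf 1_{\mu=\nu}+|aa'|\sum_{\substack{c\in O\smallsetminus\{0\}\\ e\mid c}}|K(\mu,\nu;c)|\,I(caa').
\]
\end{prop}

\begin{proof}
The upper triangular elements of $\Gamma_0(e)$ are the $u(b)h(r)$ with $b\in O$ and $r\in O^\times$. The sum over $b$ unfolds the $x$-integral to $F_S$. The $y$-integral then vanishes unless $\nu=\mu r^2$, which forces $\mu=\nu$ and $r=\pm1$. In that case the contribution is $\ll|\mu||a|^2\ll1$.

The other elements form free $U(O)\times U(O)$-orbits, indexed by $c$ and $d\in(O/c)^\times$. By \eqref{eq: Bruhat}, they contribute
\[
|\mu\nu|^{\frac12}\sum_{c}\overline{K(\mu,\nu;c)}\iint_{F_S^2}k\big(h(a)^{-1}u(-x)w(c)u(y)h(a')\big)\psi(\nu y-\mu x)\,dx\,dy.
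\]
Up to an element of $\mu_n$, the argument of $k$ is $u(-x/a^2)w(caa')u(y/a'^2)$. So the integral is at most $|aa'|^2I(caa')$ in absolute value. Finally, $|\mu\nu|^{1/2}\asymp|aa'|^{-1}$.
\end{proof}

\section{Local Estimates for Orbital Integrals and Kloosterman Sums}\label{sec: local}

\subsection{The places in $S$}

\begin{lem}\label{lem: orbital}
The function $I(t)$ vanishes outside a bounded subset of $F_S$, and $I(t)\ll|t|^{-1}$.
\end{lem}

\begin{proof}
With $X=xt$ and $Y=yt$ we have
\[
u(x)w(t)u(y)=\begin{pmatrix}X&(XY-1)/t\\t&Y\end{pmatrix},\qquad dx\,dy=|t|^{-2}dX\,dY.
\]
On the support of $k$, the entries $t$, $X$, $Y$ are bounded, and $|XY-1|_v\ll|t|_v$ for all $v\in S$. For each $v$, such pairs $(X_v,Y_v)$ form a set of measure $\ll|t|_v$. This is clear if $|t|_v$ is bounded below. If $|t|_v$ is small, then $|X|_v\asymp1$, and $Y_v$ lies in a ball of measure $\ll|t|_v$ about $1/X_v$.
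\end{proof}

\subsection{The places outside $S$}

\begin{lem}\label{lem: Kloosterman}
{\rm(1).} We have $K(\mu,\nu;c)\ll|c|^{\frac12+\ve}\,|(\mu,\nu,c)|^{\frac12}$.

{\rm(2).} If a prime $p$ divides $\mu$, $\nu$ and $c$, but $p^2\nmid c$, then $K(\mu,\nu;c)=0$.
\end{lem}

\begin{proof}
By the Chinese remainder theorem, $K(\mu,\nu;c)$ is the product over $p^j\,\|\,c$ of the sums
\[
K_p=\sum_{d\in(O/p^j)^\times}\Big(\frac dp\Big)^j\psi\Big(\frac{r(\mu\bar d+\nu d)}{p^j}\Big),
\]
where $r$ is an inverse of $c/p^j$ modulo $p^j$. In case (2), $K_p$ is the sum of the nontrivial character $(\frac{\cdot}p)$ over $(O/p)^\times$, so it is zero.

For (1), let $p^i=(\mu,\nu,p^j)$. We claim that $|K_p|\leqslant2|p|^{(i+j)/2}$. This is trivial if $i=j$. Otherwise $K_p$ is $|p|^i$ times a sum modulo $p^{j-i}$, twisted by a character modulo $p$, in which at least one of the two coefficients is a unit. If $j-i=1$, this is a Gauss sum or is covered by Weil's bound \cite{We}. If $j-i\geqslant2$, we apply stationary phase on each residue class modulo $p$, where the character is constant. As $p$ is odd, there are at most two critical points, and they are nondegenerate. Each contributes a term of absolute value $|p|^{(j-i)/2}$.
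\end{proof}

Part (2) fails on the linear group, where the corresponding local sum equals $|p|-1$.

\section{Proof of Theorem \ref{thm: basic}}\label{sec: proof}

Let $m,m'\in\CM$, and apply Proposition \ref{prop: geometric} with $\mu=em$ and $\nu=em'$. By Lemma \ref{lem: orbital}, the second term there is
\[
\ll\sum_c\frac{|K(em,em';c)|}{|c|},
\]
where $c$ runs over the nonzero multiples of $e$ for which $caa'$ lies in a fixed bounded set. Such $c$ satisfy $|c|\ll|e|M$. By Dirichlet's unit theorem, each ideal has $\ll(|e|M)^\ve$ generators of this kind.

Since $e$ is square-free, Lemma \ref{lem: Kloosterman} (2) shows that only the moduli $c=e^2c'$ contribute. For these, $|c'|\ll M/|e|$. Also $(em,em',c)$ divides $e\,(m,c')$, because $m$ is prime to $e$. By Lemma \ref{lem: Kloosterman} (1), the sum is therefore
\[
\ll\frac{(|e|M)^\ve}{|e|^{1/2}}\sum_{\substack{(c')\\|c'|\ll M/|e|}}\frac{|(m,c')|^{1/2}}{|c'|^{1/2}}\ll(|e|M)^{2\ve}\,\frac{M^{1/2}}{|e|}.
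\]
After renaming $\ve$, we have shown that
\begin{equation}\label{eq: Gram}
J(em,em')\ll\mathbf 1_{m=m'}+(|e|M)^\ve M^{\frac12}|e|^{-1}.
\end{equation}

The norm of a Hermitian matrix is at most its largest absolute row sum. Hence the Gram matrix of the $P_{em}$, $m\in\CM$, has norm
\[
\ll1+(|e|M)^\ve\,\#\CM\cdot M^{\frac12}|e|^{-1}.
\]
By \eqref{eq: pairing}, the left side of \eqref{eq: basic} is at most this norm times
\[
\int_{\Gamma_0(e)\backslash\tG_S}|\varphi_0(g)|^2dg=\|\varphi_0\|^2\prod_{p\mid e}(|p|+1)\ll|e|^{1+\ve}\|\varphi_0\|^2 .
\]
This proves the theorem. \qed

\section{Theta Functions and the Metaplectic Ramanujan Conjecture}\label{sec: Ramanujan}

Let $D=D_1D_2$ be square-free; we may assume that $|D|$ is large. For $L\geqslant|D|^\ve$, let $\mathcal L$ consist of one generator for each prime ideal $(\ell)\nmid D$ with $L\leqslant|\ell|\leqslant2L$. The prime ideal theorem gives $\#\mathcal L\asymp L/\log L$. Below, $L$ is bounded by a fixed power of $|D|$, and $\ve$ may change from line to line.

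\subsection{Bounds for theta functions}

\begin{thm}\label{thm: theta}
For $n\geqslant3$ we have
\[
|\tau_n(D,\eta)|^2\ll|D|^\ve\Big(|D_1|^{\frac{n-2}{n+2}}|D_2|^{\frac2{n+2}}+|D_2|^{\frac12}\Big).
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm: basic} to each $\vartheta_\xi$, with $e=D_1$ and $\CM=\{D_2\ell^n:\ell\in\mathcal L\}$. By Theorem \ref{thm: periodicity} and Lemma \ref{lem: tau and d},
\[
|\tau_n(D,\eta)|^2\sum_{\ell\in\mathcal L}|\ell|=\sum_{\ell\in\mathcal L}|\tau_n(D\ell^n,\eta)|^2\ll|D|^\ve\big(|D_1|+L^{1+\frac n2}|D_2|^{\frac12}\big).
\]
Consequently,
\[
|\tau_n(D,\eta)|^2\ll|D|^\ve\big(|D_1|L^{-2}+L^{\frac n2-1}|D_2|^{\frac12}\big).
\]
Now take $L=|D|^\ve\max\big\{1,(|D_1|/|D_2|^{1/2})^{2/(n+2)}\big\}$.
\end{proof}

Theorem \ref{thm: main1} is the case $D_2=1$.

\subsection{Proof of Theorem \ref{thm: main2}}

Part (1) is Theorem \ref{thm: basic} with $e=D_1$ and $\CM=\{D_2\}$.

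Write $|D_1|=|D|^x$. Under the hypothesis of (2), we may multiply prime factors one at a time until
\[
\tfrac13-\tfrac23\sigma\leqslant x\leqslant\tfrac13+\tfrac13\sigma.
\]
Then (2) follows from (1). These two parts hold for all $\varphi\in\CA$, so by Lemma \ref{lem: tau and d} they also hold for $\tau_n$.

For (3), take $e=D_1$ and $\CM=\{D_2\ell^{2i}:\ell\in\mathcal L,\ 1\leqslant i\leqslant2n\}$. Lemma \ref{lem: Hecke} and Theorem \ref{thm: basic} give
\[
d_\varphi(D)^2\ll|D|^\ve\big(|D_1|L^{-1}+L^{2n}|D_2|^{\frac12}\big).
\]
With $L=|D|^\ve\max\big\{1,(|D_1|/|D_2|^{1/2})^{1/(2n+1)}\big\}$, we obtain
\begin{equation}\label{eq: amplified}
d_\varphi(D)^2\ll|D|^\ve\Big(|D_1|^{\frac{2n}{2n+1}}|D_2|^{\frac1{4n+2}}+|D_2|^{\frac12}\Big).
\end{equation}
Theorem \ref{thm: theta} implies the same bound for $|\tau_n(D,\eta)|^2$. Indeed, the first term in either bound is a weighted geometric mean of $|D_1|$ and $|D_2|^{1/2}$, and the weight of $|D_1|$ is smaller in Theorem \ref{thm: theta}.

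We claim that $D_1$ can be chosen with
\[
\min\{\sigma,1/3\}\leqslant x\leqslant1/2.
\]
If $D$ has a prime factor of norm at least $|D|^{1/3}$, take the smaller of this prime and its cofactor. Otherwise $D$ has a divisor with norm between $|D|^{1/3}$ and $|D|^{2/3}$, and we take the smaller of this divisor and its cofactor.

For such $x$, the exponents of $|D|$ in the two terms of \eqref{eq: amplified} are at most
\[
\frac12-\frac1{8n+4}\qquad\text{and}\qquad\frac12-\frac12\min\Big\{\sigma,\frac13\Big\}.
\]
Taking square roots gives (3). \qed

\begin{rem}
Suppose that $F/\BQ$ is Galois and not cyclic, and that $S$ is Galois stable and contains the ramified places. Then every rational prime outside $S$ splits into at least two primes of equal norm. So Theorem {\rm\ref{thm: main2} (3)} gives the exponent $1/4-1/(16n+8)$ for all square-free $D\in\BZ$, primes included. This applies to $F=\BQ(\mu_n)$ whenever $(\BZ/n)^\times$ is not cyclic.
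\end{rem}

\subsection{Short sums of Gauss sums}

\begin{cor}\label{cor: Gauss}
Fix $V\in C_c^\infty(F_S^\times)$. For square-free $D=D_1D_2$ and $y\in F_S^\times$ with $|y|\leqslant|D|^{1/2}$, we have
\[
\sum_{c\in O\smallsetminus\{0\}}g(D,c)V(c/y)\ll|y|\,|D|^\ve\big(|D_1|^{\frac12}+|D_2|^{\frac14}\big).
\]
\end{cor}

Estimating the terms individually gives $|y|^{3/2}|D|^\ve$. If $D$ has a divisor of norm about $|D|^{1/3}$, the corollary gives $|y||D|^{1/6+\ve}$.

\begin{proof}
We may assume that $V$ is supported in one class modulo $n$-th powers. Fix $\beta\in C_c^\infty(F_S)$ such that $\widehat\beta$ does not vanish on $\Omega$. Define
\[
\phi\big(\zeta u(x')w(t)u(x)\big)=\zeta V(t)\beta(x),
\]
and extend $\phi$ by zero. It is smooth, genuine, left $U$-invariant and compactly supported modulo $U$. By \cite{DM}, we may write it as a finite sum $\sum_iR(f_i)\phi_i$, where the $\phi_i$ have the same four properties.

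Choose $a$ with $Da^2\in\Omega$, and put $b=ay$. Then $|b|\asymp|y|/|D|^{1/2}\ll1$. Let
\[
\varphi(g)=\sum_{\gamma\in U(O)\backslash\Gamma}\phi(h(b)\gamma g),
\]
and define $\varphi_i$ from $\phi_i$ in the same way, so that $\varphi=\sum_iR(f_i)\varphi_i$.

We claim that the series for $\varphi_i(g)$ has boundedly many nonzero terms, uniformly in $g$ and $b$. These terms correspond to primitive rows $r\in O^2$ with $rg\in bC$, where $C$ is a fixed compact subset of $\prod_{v\in S}(F_v^2\smallsetminus\{0\})$. Fix one such $r$. For any other such row $r'$, the integer $\det(r,r')$ lies in $b^2$ times a fixed bounded set. As $|b|\ll1$, it takes boundedly many values. Two rows with the same determinant differ by $xr$, where $x\in O$ and $xrg\in b(C-C)$. This confines $x$ to a bounded set, and the claim follows.

By Cauchy's inequality and unfolding,
\[
\|\varphi_i\|^2\ll\int_{U(O)\backslash\tG_S}|\phi_i(h(b)g)|^2dg\ll|b|^2 .
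\]
So Theorem \ref{thm: basic} gives
\[
d_\varphi(D)\ll|b|\,|D|^\ve\big(|D_1|^{\frac12}+|D_2|^{\frac14}\big).
\]
On the other hand, \eqref{eq: Bruhat} and \eqref{eq: move h} give
\[
|W_\varphi^D(h(a))|=|a|^2\,|\widehat\beta(Da^2)|\,\Big|\sum_cg(D,c)V(c/y)\Big|,
\]
since the Hilbert symbols which arise are constant on the support of $V(c/y)$. The corollary follows from $|a|^2\asymp|D|^{-1}$.
\end{proof}

\end{document}
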